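\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,dsfont,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}[1]{\mathds{1}_{#1}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[Sublinear weak type estimates for cubes and $q$-balls]
{Sublinear weak type $(1,1)$ estimates for the Hardy--Littlewood maximal functions over cubes and $q$-balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stein and Str\"omberg proved in 1983 that the weak type $(1,1)$ constant of the centered Hardy--Littlewood maximal function over any convex symmetric body in $\RR^d$ is $O(d\log d)$. We improve this bound for every non-Euclidean $q$-ball. For cubes, both in $\RR^d$ and in $\ZZ^d$, we show that the constant is $o(d)$. For $q$-balls in $\RR^d$ with fixed $q\in[1,\infty)$ we obtain $O(\sqrt d\,(\log d)^3)$, and for the cross-polytope we obtain $O((\log d)^6)$.
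\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of the results}
Let $G\subset\RR^d$ be a convex symmetric body and let $G_r:=rG$. For $I\subseteq(0,\infty)$ we put
\[
M_r^Gf(x):=\frac1{|G_r|}\int_{G_r}f(x-y)\dif y,
\qquad
M_I^Gf:=\sup_{r\in I}|M_r^Gf|.
\]
Let $C(G,1)$ be the best constant $C$ in the inequality
\[
\sup_{\lambda>0}\lambda\,\big|\{M^G_{(0,\infty)}f>\lambda\}\big|\le C\|f\|_{L^1(\RR^d)}.
\]
Its counterpart on $\ZZ^d$, for the averages over $G_r\cap\ZZ^d$, is denoted by $\mathcal C(G,1)$. We are interested in the $q$-balls $B^q=B^q(d):=\{x\in\RR^d:|x|_q\le1\}$, $q\in[1,\infty]$.

Stein and Str\"omberg \cite{StSt} proved that
\begin{equation}\label{eq:SS}
C(G,1)\lesssim d\log d,\qquad d\ge2,
\end{equation}
for every $G$. As far as we know, the order in \eqref{eq:SS} has not been improved for any $q$-ball with $q\ne2$. We show that the growth is sublinear for all of them. We begin with cubes.

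\begin{theorem}\label{thm:cube}
For all $d\ge16$ we have
\[
\mathcal C(B^\infty(d),1)=C(B^\infty(d),1)\lesssim \frac{d}{(\log\log d)^{1/40}}.
\]
\end{theorem}

Let us comment on this statement.
\begin{itemize}
\item[(i)] The equality is due to Kosz, Mirek, Plewa and Wr\'obel \cite[Theorem 1]{KMPW}. Our contribution is the upper bound.
\item[(ii)] These constants tend to infinity by a theorem of Aldaz \cite{Ald}. Iakovlev and Str\"omberg \cite{IS} showed that they are $\gtrsim d^{1/4}$.
\item[(iii)] The two factors in \eqref{eq:SS} have different origins. There are $\log d$ dyadic scales which interact with each other, and each scale contains $d$ essentially different radii. Our proof gains in both places. The gain within one scale is small, and the true order of growth remains undetermined.
\end{itemize}

Much more is known for $p>1$. Dimension-free $L^p(\RR^d)$ bounds were obtained by M\"uller \cite{Mul} for $q<\infty$ and by Bourgain \cite{Bou} for $q=\infty$. On $\ZZ^d$ such bounds were conjectured in \cite{KMPW}; they were recently proved for Euclidean balls in \cite{HNW,JS} and for cubes in \cite{MSW}, which completes \cite{BMSW}. At the endpoint, the improvements of \eqref{eq:SS} concern the Euclidean ball and rely on the heat semigroup. The bound $C(B^2(d),1)\lesssim d$ from \cite{StSt} was lowered to $\sqrt d\log d$ by Spector and Stockdale \cite{SpSt}, and to $\log\log d$ in a preprint of Wang, Yu, Zhang, Zhang and Zhao \cite{WYZ}.

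Our second result gains a power of $d$ for every finite $q$.

\begin{theorem}\label{thm:q}
For every $q\in[1,\infty)$ and all $d\ge2$ we have
\[
C(B^q(d),1)\lesssim_q\sqrt d\,(\log d)^3.
\]
\end{theorem}

This is new for $q\neq2$. The point of the proof is that slightly smoothed averages over $q$-balls solve the evolution equation of a random walk, up to an error which is small in $L^1$. For $q=1$ an exact identity makes the error much smaller, and we get our last result.

\begin{theorem}\label{thm:1}
For all $d\ge2$ we have
\[
C(B^1(d),1)\lesssim(\log d)^6.
\]
\end{theorem}

The three theorems are proved in Sections \ref{sec:cube}, \ref{sec:q} and \ref{sec:1}, respectively. We have not optimized the exponents of the logarithms. Our methods do not settle the following problem.

\begin{question}
Is $C(G,1)\lesssim d$ for all convex symmetric bodies $G\subset\RR^d$? Is $C(B^\infty(d),1)\lesssim d^{1-c}$ for some $c>0$?
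\end{question}

\subsection{Notation and standard facts}
\begin{enumerate}
\item The symbols $\lesssim$, $\gtrsim$, $\simeq$ hide absolute constants, unless a dependence is indicated. Since $C(G,1)\le3^d$, we may assume that $d$ is large. It also suffices to consider bounded, compactly supported $f\ge0$. We drop the superscript $G$.
\item We set $\NN_d:=\{1,\dots,d\}$ and $\DD:=\{2^n:n\in\ZZ\}$. The norm in $L^p(\RR^d)$ is $\|\cdot\|_p$, and the weak $L^1$ quasi-norm is $\|\cdot\|_{1,\infty}$. Fourier transforms are taken with the kernel $e^{-iy\cdot\theta}$.
\item For $f\ge0$, comparison of volumes gives
\begin{equation}\label{eq:mono}
M_tf\le eM_rf,\qquad t\le r\le(1+1/d)t.
\end{equation}
In particular, $\|M_{[1,2]}f\|_1\lesssim d\|f\|_1$.
\item We use the localization theorem of Naor and Tao \cite{NT}. Suppose that in a metric measure space, multiplying the radius of a ball by $1+1/d$ increases its measure at most by a bounded factor. Then the weak type $(1,1)$ norm of the centered maximal operator is controlled by one plus the supremum over $r>0$ of the corresponding norms for radii in $[r,dr]$. By dilation invariance this reads
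\begin{equation}\label{eq:NT}
C(G,1)\lesssim1+\|M_{[1,d]}\|_{L^1\to L^{1,\infty}}.
\end{equation}
\end{enumerate}

\section{Conditional laws of one coordinate: Proof of Theorem \ref{thm:cube}}\label{sec:cube}

In this section $G=B^\infty$. We view $M_rf$ as the density of a noisy observation of a random point with density $f$. We then study the law of one coordinate of this point, given the observations of the other coordinates.

The plan is as follows. The averages $M_rf$ and $M_{r-1/d}f$ can differ substantially only if this law has lumps of mass in short intervals. A lump makes the observed value of $M_rf$ decrease quickly with $r$, unless there is another lump at distance almost exactly $2r$. This exception cannot occur for most $r$ if the law varies slowly with $r$. We enforce slow variation by revealing a few random coordinates. This last device is the pinning method of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}.

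\subsection{The probabilistic setting}
Fix a bounded, compactly supported probability density $f$ and a level $\lambda>0$. Our parameters are $r\in[1,4]$, $\tau\in[0,1]$ and $\delta\in\DD\cap[1/d,1/4]$. Consider the following independent random objects:
\begin{itemize}
\item a point $A\in\RR^d$ with density $f$, and a uniform point $U\in[-1,1]^d$;
\item a set $S\subseteq\NN_d$ containing each index independently with probability $\tau$;
\item a uniform index $i\in\NN_d$, a uniform sign $\sigma$, and a uniform $T\in[\delta,2\delta]$;
\item a real number $\xi$ with density $\frac12e^{-|t|}$.
\end{itemize}
Define $X=X^{r,\tau}$ by $X_j:=A_j+rU_j\ind{\{j\notin S\}}$. Given $S$, it has a density $p_{r,S}$, and $p_r:=p_{r,\emptyset}=M_rf$. Let $X'$ be $X$ with the $i$-th coordinate deleted.

Given $i$ and $S$, let $m$ be the random measure on $\RR$ whose density at $t$ is the joint density of $(X',A_i)$ evaluated at $(X',t)$. If $i\notin S$ and $x$ agrees with $X$ off the $i$-th coordinate, then
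\begin{equation}\label{eq:window}
p_{r,S}(x)=\frac{m([x_i-r,x_i+r])}{2r}.
\end{equation}
To localize $m$ near $A_i$, we put $Z:=A_i+\xi$ and
\[
\varrho=\varrho^{r,\tau}:=\frac12\int e^{-|t-Z|}\dif m(t),
\qquad
\dif\pi(t)=\dif\pi^{r,\tau}(t):=\frac{e^{-|t-Z|}}{2\varrho}\dif m(t).
\]
Thus $\pi$ is the conditional law of $A_i$ given the $\sigma$-field $\mathcal F^{r,\tau}$ generated by $i$, $S\setminus\{i\}$, $X'$ and $Z$. The event $\{i\notin S\}$ is independent of $(A,m,Z,\sigma,T)$. Clearly,
\begin{equation}\label{eq:mpi}
m(E)\simeq\varrho e^{|\xi|}\pi(E),\qquad E\subseteq[A_i-10,A_i+10].
\end{equation}

\begin{lemma}\label{lem:zeta}
Let $\zeta:=\min\{\pi([A_i,A_i+1]),\pi([A_i-1,A_i])\}$. Then $\EE\zeta^{-1/2}\lesssim1$. Moreover, for a suitable absolute constant $C$, the variable $\Lambda:=C+|\xi|+\log(1/\zeta)$ satisfies $\EE\Lambda\lesssim1$ and
\[
\Big|\log\frac{m(I)}{2r\varrho}\Big|\le\Lambda
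\]
for every interval $I\subseteq[A_i-10,A_i+10]$ containing $[A_i,A_i+1]$ or $[A_i-1,A_i]$.
\end{lemma}

\begin{proof}
Let $\gamma\in(0,1)$. In each interval $[k,k+1]$, the points $a$ with $\pi([a,k+1])\le\gamma$ or $\pi([k,a])\le\gamma$ have $\pi$-measure at most $2\gamma$. Sum over the $k\in\ZZ$ for which this interval meets $\{a:|a-Z|\le\log(1/\gamma)\}$. Since $\PP[|\xi|>\log(1/\gamma)]=\gamma$, we get $\PP[\zeta\le\gamma]\lesssim\gamma\log(e/\gamma)$. This gives both moment bounds. The last claim follows from \eqref{eq:mpi}.
\end{proof}

Let $J,J'$ run over the dyadic intervals of length $\delta$. For $h\in\RR$ set
\[
\|\pi\|_\delta^2:=\sum_J\pi(J)^2,
\qquad
R_h(\pi):=\sum_{\operatorname{dist}(J+h,J')\le4\delta}\pi(J)\pi(J').
\]
Then $R_h=R_{-h}$ and
\begin{equation}\label{eq:R1}
\EE\big[\pi([A_i+h-4\delta,A_i+h+4\delta])\,\big|\,\mathcal F^{r,\tau}\big]\le R_h(\pi)\lesssim\|\pi\|_\delta^2.
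\end{equation}
For any probability measures $\pi,\pi'$ we also have
\begin{equation}\label{eq:R2}
|R_h(\pi)-R_h(\pi')|\lesssim\|\pi-\pi'\|_\delta,
\qquad
\int_\RR R_h(\pi)\dif h\lesssim\delta.
\end{equation}
The lumps occurring near the level $\lambda$ are measured by
\[
\kappa_W(r,\tau,\delta):=\EE\big[\ind{\{|\log(\varrho/\lambda)|\le W\}}\|\pi\|_\delta^2\big],
\qquad W\in[1,\infty].
\]

Let $X^{[t]}$ denote $X$ with the $i$-th coordinate replaced by $A_i+\sigma(r-t)$. The next lemma is where we use the product structure of the cube.

\begin{lemma}\label{lem:face}
For every bounded Borel function $\varphi$ we have
\[
\Big|\int\varphi\,\partial_rp_{r,S}-\frac dr\,\EE\big[\ind{\{i\notin S\}}\big(\varphi(X^{[0]})-\varphi(X^{[T]})\big)\,\big|\,S\big]\Big|
\lesssim\|\varphi\|_\infty\sqrt{d/\delta}.
\]
\end{lemma}

\begin{proof}
Fix $S$. The map $r\mapsto p_{r,S}\in L^1$ is of class $C^1$, and the product rule gives
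\[
\int\varphi\,\partial_rp_{r,S}=\frac dr\,\EE\big[\ind{\{i\notin S\}}\big(\varphi(X^{[0]})-\varphi(X)\big)\big].
\]
Put $b(u):=(r/\delta)\ind{[\delta,2\delta]}(r-r|u|)-1$. Then
\[
d\,\EE\big[\ind{\{i\notin S\}}\big(\varphi(X^{[T]})-\varphi(X)\big)\big]
=\EE\Big[\varphi(X)\sum_{j\notin S}b(U_j)\Big].
\]
The variables $b(U_j)$ are independent, with mean zero and variance at most $r/\delta$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:incr}
Let $1+1/d\le r\le3$ and $W\in[1,\infty]$. Let $\vartheta\colon\RR\to[0,1]$ be a $1$-Lipschitz function with $\vartheta(t)=0$ for $|t|>W/2$. Then
\[
\int_{\{p_r>0\}}\vartheta\Big(\log\frac{p_r}\lambda\Big)\frac{(p_{r-1/d}-p_r)_+^2}{p_r}
\lesssim(d\delta)^{-1/2}+W^{-1}+\kappa_W(r,0,\delta)^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $\varphi:=\vartheta(\log(p_r/\lambda))(p_{r-1/d}/p_r-1)_+$ on $\{p_r>0\}$, and $\varphi:=0$ elsewhere. By \eqref{eq:mono} we have $0\le\varphi\le e$. The left-hand side equals $-\int_{r-1/d}^r\int\varphi\,\partial_tp_t\dif x\dif t$, and we apply Lemma \ref{lem:face} at each radius $t$, with $\tau=0$. The error terms contribute $O((d\delta)^{-1/2})$.

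The law of $(i,A,X')$ at radius $t$ is at most $e$ times its law at radius $r$. So it remains to bound $\EE|\varphi(x)-\varphi(y)|$ uniformly in $t$, where $x$ and $y$ agree with $X^{r,0}$ off the $i$-th coordinate, and
\[
x_i=A_i+\sigma t,\qquad y_i=A_i+\sigma(t-T).
\]
Let $E$ be the set of points within distance $4\delta$ of $\{A_i,A_i+2\sigma r\}$. For $r'\in\{r,r-1/d\}$, the intervals of radius $r'$ around $x_i$ and $y_i$ differ only inside $E$. Hence $|p_{r'}(x)-p_{r'}(y)|\lesssim m(E)$; for the smaller radius we enlarge the remaining sides of the cube, at the cost of a factor $e$. For $r'=r$ both intervals contain the segment joining $A_i$ and $A_i+\sigma$. Therefore \eqref{eq:window} and \eqref{eq:mpi} give
\[
|\varphi(x)-\varphi(y)|\lesssim\min\{1,\pi(E)/\zeta\}\le(\pi(E)/\zeta)^{1/3}.
\]
By Lemma \ref{lem:zeta}, we have $\varphi(x)=\varphi(y)=0$ unless $\Lambda>W/2$ or $|\log(\varrho/\lambda)|\le W$. The first event has probability $O(1/W)$. By H\"older's inequality and \eqref{eq:R1}, the second contributes at most a constant times
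\[
\big(\EE[\ind{\{|\log(\varrho/\lambda)|\le W\}}\pi(E)]\big)^{1/3}\big(\EE\zeta^{-1/2}\big)^{2/3}
\lesssim\kappa_W(r,0,\delta)^{1/3}.\qedhere
\]
\end{proof}

\subsection{A single scale}
We first show that lumps near a fixed level must come in pairs at distance $2r$.

\begin{lemma}\label{lem:pair}
For $\tau\le1/2$ and $1\le W<\infty$ we have
\[
\int_1^3\kappa_W(r,\tau,\delta)\dif r
\lesssim W(d\delta)^{-1/2}+W^{-1}+\Big(\int_1^3\EE R_{2r}(\pi^{r,\tau})\dif r\Big)^{1/3}.
\]
\end{lemma}

\begin{proof}
Define $\Phi$ on $[0,\infty)$ by $\Phi(0)=0$ and
\[
\Phi'(t)=\max\{-2W,\min\{\log(t/\lambda),2W\}\}.
\]
The function $r\mapsto\int\Phi(p_{r,S})$ is bounded in absolute value by $2W$, and its derivative is $\int\Phi'(p_{r,S})\partial_rp_{r,S}$. Integrating in $r$ and using Lemma \ref{lem:face}, we obtain
\begin{equation}\label{eq:budget}
\int_1^3\EE\big[\ind{\{i\notin S\}}\big(\Phi'(p_{r,S}(X^{[T]}))-\Phi'(p_{r,S}(X^{[0]}))\big)\big]\frac{\dif r}r
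\lesssim W(d\delta)^{-1/2}.
\end{equation}
Suppose that $\sigma=1$; the other case is symmetric. Put
\[
n:=m([A_i,A_i+2r-T]),\quad
\alpha:=m([A_i-T,A_i]),\quad
\beta:=m([A_i+2r-T,A_i+2r]).
\]
By \eqref{eq:window}, the difference in \eqref{eq:budget} equals $\Gamma_\alpha-\Gamma_\beta$, where
\[
\Gamma_a:=\Phi'\Big(\frac{n+a}{2r}\Big)-\Phi'\Big(\frac n{2r}\Big)\ge0.
\]
By independence, the indicator in \eqref{eq:budget} only produces the factor $1-\tau\ge1/2$.

From \eqref{eq:mpi} we get
\[
\Gamma_\beta\le\log(1+\beta/n)\lesssim\big(\pi([A_i+2r-2\delta,A_i+2r])/\zeta\big)^{1/3}.
\]
As in the previous proof, this yields $\EE\Gamma_\beta\lesssim(\EE R_{2r}(\pi))^{1/3}$.

If $|\log(\varrho/\lambda)|\le W$ and $\Lambda\le W$, then the truncation in $\Phi'$ plays no role in $\Gamma_\alpha$. In this case
\[
\Gamma_\alpha=\log(1+\alpha/n)\gtrsim\pi([A_i-\delta,A_i]).
\]
For $\sigma=-1$ we get the interval $[A_i,A_i+\delta]$ instead. Together these two intervals cover the dyadic interval of length $\delta$ containing $A_i$. Hence
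\[
\kappa_W(r,\tau,\delta)\lesssim\EE\Gamma_\alpha+\PP[\Lambda>W].
\]
Combining the bounds for $\Gamma_\alpha$ and $\Gamma_\beta$ with \eqref{eq:budget} proves the lemma.
\end{proof}

Next we show that such pairs are rare whenever revealing more coordinates has little effect. Put
\[
c(\tau,\delta):=\int_1^3\EE\|\pi^{r,\tau}\|_\delta^2\dif r\in[0,2].
\]

\begin{lemma}\label{lem:stable}
The function $c$ is nondecreasing in both variables. If $\eta>0$ and $\tau+\eta\le\tau'\le1$, then
\[
\int_1^3\EE R_{2r}(\pi^{r,\tau})\dif r
\lesssim\delta/\eta+\big(c(\tau',\delta)-c(\tau,\delta)+\eta\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $t\in[1,3]$ and $r\in[t,t+\eta]$. We couple the models with parameters $(r,\tau)$ and $(t,\tau')$, using the same $A$, $i$ and $\xi$. Let $S_0$ contain each index independently with probability $1-t/r\le\eta$. For $j\notin S_0$ we use the same noise in both models, uniform on $[-t,t]$. For $j\in S_0$ the noise in the first model is instead uniform on $\{y:t<|y|\le r\}$. This makes it uniform on $[-r,r]$ overall. Since $\tau'\ge\tau+\eta$, we can choose the revealed set $S'$ of the second model so that $S'\supseteq S\cup S_0$.

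Enlarge $\mathcal F^{t,\tau'}$ by adding $S$, $S_0$, $S'$ and the noise variables with indices in $S'\setminus\{i\}$. This does not change the conditional law of $A_i$. The enlarged $\sigma$-field contains $\mathcal F^{r,\tau}$, so
\begin{equation}\label{eq:mart}
\pi^{r,\tau}=\EE[\pi^{t,\tau'}\,|\,\mathcal F^{r,\tau}].
\end{equation}
Taking $t=r$ shows that $c$ is monotone in $\tau$. Monotonicity in $\delta$ holds because dyadic partitions are nested.

By \eqref{eq:R2}, \eqref{eq:mart} and orthogonality,
\[
\EE R_{2r}(\pi^{r,\tau})\lesssim\EE R_{2r}(\pi^{t,\tau'})
+\big(\EE\|\pi^{t,\tau'}\|_\delta^2-\EE\|\pi^{r,\tau}\|_\delta^2\big)^{1/2}.
\]
Average over $r\in[t,t+\eta]$ and integrate over $t\in[1,3]$. The first term on the right gives $O(\delta/\eta)$ by \eqref{eq:R2}. For a bounded function of $r$ alone, this operation gives its integral over $[1,3]$ up to $O(\eta)$. The claim now follows from the Cauchy--Schwarz inequality.
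\end{proof}

Revealing coordinates changes $\varrho$, and we need to know by how much.

\begin{lemma}\label{lem:level}
If $f$ is constant on the dyadic cubes of side $\eps_0\in[1/(2d),1/d]$, then
\[
\EE\big|\log(\varrho^{r,\tau}/\varrho^{r,0})\big|\lesssim1+\tau d\log d.
\]
\end{lemma}

\begin{proof}
Fix $i$ and $S$; we may assume that $i\notin S$. Let $Y$ consist of $Z$ and the $X_j$ with $j\notin S\cup\{i\}$. Let $F$ be the joint density of $(A_S,Y)$. Then
\[
\varrho^{r,\tau}=F(A_S,Y),
\qquad
\varrho^{r,0}=\tilde F(A_S+rU_S,Y),
\]
where $\tilde F(\cdot,y)$ is the average of $F(\cdot,y)$ over cubes of radius $r$ in $\RR^S$. Integrating against the law of $(A_S,Y,U_S)$ gives $\EE[\varrho^{r,0}/\varrho^{r,\tau}]\le\int\tilde F=1$. This controls the positive part of $\log(\varrho^{r,0}/\varrho^{r,\tau})$.

The function $F(\cdot,y)$ is constant on dyadic cubes of side $\eps_0$. The interval of radius $r$ around $A_j+rU_j$ meets the dyadic interval containing $A_j$ in a set of length at least $\eps_0(1-|U_j|)/2$. Thus
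\[
\varrho^{r,0}\ge\varrho^{r,\tau}\prod_{j\in S}\frac{\eps_0(1-|U_j|)}{4r},
\]
and the negative part has expectation $O(|S|\log d)$.
\end{proof}

\begin{proposition}\label{prop:single}
We have $\|M_{[1,2]}\|_{L^1\to L^{1,\infty}}\lesssim d(\log\log d)^{-1/36}$.
\end{proposition}

\begin{proof}
Let $\bar f$ be obtained by averaging $f$ over the dyadic cubes of side $\eps_0\in[1/(2d),1/d]$. Then $M_rf\le eM_{r+\eps_0}\bar f$. So we may assume that $f=\bar f$, provided we allow radii in $[1,2+1/d]$. By \eqref{eq:mono} it suffices to estimate $\lambda|\{\max_jp_{r_j}>2\lambda\}|$ for one grid
\begin{equation}\label{eq:grid}
r_j:=r_0+j/d,\qquad0\le j\le d+1,\qquad r_0\in[1,1+1/d].
\end{equation}

Let $K_0:=(\log d)^2$ and $K_{n+1}:=K_n^8$. Let $N$ be the largest integer with $K_{N+1}\le\sqrt d$, so that $N\simeq\log\log d$. Put $\tau_n:=K_n/d$, and take $\delta_n\in\DD$ with $K_n^6\le d\delta_n<2K_n^6$. Since $c$ is monotone and bounded, there is $0\le n<N$ such that
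\[
c(\tau_{n+1},\delta_n)-c(\tau_n,\delta_n)\le c(\tau_{n+1},\delta_{n+1})-c(\tau_n,\delta_n)\le2/N.
\]
Write $K,\tau,\delta$ for $K_n,\tau_n,\delta_n$. Lemma \ref{lem:stable} with $\eta=K^7/d$ and $\tau'=\tau_{n+1}$ gives $\int_1^3\EE R_{2r}(\pi^{r,\tau})\dif r\lesssim N^{-1/2}$. Lemma \ref{lem:pair} with $W=2K^2$ then gives
\[
\int_1^3\kappa_{2K^2}(r,\tau,\delta)\dif r\lesssim K^{-1}+N^{-1/6}\lesssim N^{-1/6}.
\]
Since $\pi^{r,0}=\EE[\pi^{r,\tau}|\mathcal F^{r,0}]$, Jensen's inequality and Lemma \ref{lem:level} imply
\[
\kappa_{K^2}(r,0,\delta)
\le\EE\big[\ind{\{|\log(\varrho^{r,0}/\lambda)|\le K^2\}}\|\pi^{r,\tau}\|_\delta^2\big]
\le\kappa_{2K^2}(r,\tau,\delta)+O\Big(\frac{\log d}K\Big).
\]
Apply Lemma \ref{lem:incr} with $W=K^2$ and a function $\vartheta$ equal to $1$ on $[-1,1]$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:flux}
\int_{1+1/d}^3\int_{\{\lambda/e\le p_r\le e\lambda\}}(p_{r-1/d}-p_r)_+\dif x\dif r\lesssim N^{-1/36}.
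\end{equation}

Finally, let $\Theta(t):=\min\{(t-\lambda)_+,\lambda\}$. If $\Theta(p_{r_{j-1}})>\Theta(p_{r_j})$ at some point, then $\lambda/e\le p_{r_j}\le2\lambda$ there, by \eqref{eq:mono}. Telescoping, we get
\[
\max_j\Theta(p_{r_j})\le p_{r_{d+1}}+\sum_{j=1}^{d+1}\ind{\{\lambda/e\le p_{r_j}\le e\lambda\}}(p_{r_{j-1}}-p_{r_j})_+.
\]
Integrate over $\RR^d$ and average over $r_0$. By \eqref{eq:flux}, some grid satisfies $\lambda|\{\max_jp_{r_j}>2\lambda\}|\lesssim dN^{-1/36}$.
\end{proof}

\subsection{Summing over the scales}
To avoid losing a factor $\log d$, we need a better estimate for functions which are nearly flat at a coarse resolution.

\begin{proposition}\label{prop:flat}
Let $\eps\in\DD\cap[d^{-1/4},1/4]$. Suppose that the averages of the probability density $f$ over dyadic cubes of side $\eps$ are at most $D$, and that $\{f\neq0\}+B_3^\infty$ lies in a set of measure $V$. If $DV\le e^{14\eps d}$, then
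\[
\|M_{[1,2]}f\|_1\lesssim d\eps^{1/12}.
\]
\end{proposition}

\begin{proof}
Take $\tau=0$, $\delta=\eps$ and $r\in[1,3]$. Let $\bar A=\bar A_1\times\dots\times\bar A_d$ be the dyadic cube of side $\eps$ containing $A$. Write $H$ for Shannon entropy and $h$ for differential entropy. We have
\[
H(\bar A)\ge-\log(D\eps^d),\qquad
h(X|\bar A)\ge h(X|A)=d\log(2r),\qquad
h(X)\le\log V.
\]
Consequently,
\[
\sum_{j=1}^dH(\bar A_j|X)\ge H(\bar A|X)=H(\bar A)+h(X|\bar A)-h(X)\ge d\log(2r/\eps)-14\eps d.
\]
Given $X$, each $\bar A_j$ takes at most $2r/\eps+2$ values. So the relative entropy of its conditional law, with respect to the uniform law on these values, is $O(\eps)$ on average over $X$ and $j$. By Pinsker's inequality,
\[
\EE\max_J\PP[A_i\in J\,|\,i,X]\lesssim\eps^{1/2}.
\]

The law of $A_i$ given $(i,X)$ is the normalized restriction of $m$ to $I:=[X_i-r,X_i+r]$. Outside an event of probability at most $\eps$ we have $\bar A_i\subseteq I$, and then $\pi(\bar A_i)\lesssim m(\bar A_i)/m(I)$ by \eqref{eq:mpi}. Hence
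\[
\kappa_\infty(r,0,\eps)=\EE\pi(\bar A_i)\lesssim\eps^{1/2}.
\]
For $r\ge1+1/d$, Lemma \ref{lem:incr} with $W=\infty$ and $\vartheta\equiv1$, followed by the Cauchy--Schwarz inequality, gives $\|(p_{r-1/d}-p_r)_+\|_1\lesssim\eps^{1/12}$. It remains to use \eqref{eq:mono} and to telescope along a grid \eqref{eq:grid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Let $f\ge0$ be bounded and compactly supported, now of arbitrary mass. By \eqref{eq:NT} and homogeneity, it suffices to estimate $|\{M_{[1,d]}f>3\}|$. Put $L:=\lfloor\log_2d\rfloor$. The indices $k$ and $l$ will run over $\{0,\dots,L\}$, and $M^k:=M_{[2^k,2^{k+1}]}$. Note that $\sum_le^{-d2^{-l}}\le1$.

Let $E_jf(a)$ be the average of $f$ over the dyadic cube of side $2^j$ containing $a$. With the convention $\sup\emptyset=-\infty$, define
\[
\alpha_l(a):=\sup\{j\in\ZZ:E_jf(a)>e^{-2d2^{-l}}\},
\qquad
\beta_l(a):=\sup\{j\in\ZZ:E_jf(a)>e^{5d2^{-l}}\}.
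\]
The set
\[
I(a):=\{k:\beta_l(a)-l<k\le\alpha_l(a)+l\ \text{ for all }l\}
\]
is an interval of integers, possibly empty.

\medskip\noindent\textbf{Step 1: scales outside $I(a)$.}
The set $\{\alpha_l<k-l\}$ is a union of dyadic cubes of side $2^{k-l}$, on each of which $f$ has average at most $e^{-2d2^{-l}}$. Thus
\[
M^k(f\ind{\{\alpha_l<k-l\}})\le(1+2^{-l})^de^{-2d2^{-l}}\le e^{-d2^{-l}}.
\]
Let $\Omega$ be the union of the concentric dilates $(1+4\cdot2^{-l})Q$, over all $l$ and all maximal dyadic cubes $Q$ on which $f$ has average greater than $e^{5d2^{-l}}$. Then $|\Omega|\le\|f\|_1$, and $M^k(f\ind{\{\beta_l\ge k+l\}})$ vanishes outside $\Omega$.

For $k\in I(a)$, let $l(a,k)$ be the largest $l$ such that $k\pm2l\in I(a)$. Then $l(a,k)\le L/4$. Put
\[
f_{k,l}(a):=f(a)\ind{\{k\in I(a),\ l(a,k)=l\}}.
\]
Since $I(a)$ is an interval, we have $\sum_kf_{k,l}\le4f$ for each $l$. For any integer $l_0\ge2$, we have shown that outside $\Omega$
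\begin{equation}\label{eq:split}
M^kf\le1+M^k\Big(\sum_{l<l_0}f_{k,l}\Big)+\sum_{l\ge l_0}M^kf_{k,l}.
\end{equation}

\medskip\noindent\textbf{Step 2: scales deep inside $I(a)$.}
Let $2\le l\le L/4$ and $\eps:=2^{-l}$. If $f_{k,l}(a)\ne0$, then $\beta_l(a)<k-l$ and $\alpha_l(a)\ge k+l$. By the first inequality, the averages of $f_{k,l}$ over dyadic cubes of side $\eps2^k$ are at most $e^{5\eps d}$. By the second, $\{f_{k,l}\ne0\}+B^\infty_{3\cdot2^k}$ is covered by the $(1+6\eps)$-dilates of the maximal dyadic cubes on which $f$ has average greater than $e^{-2\eps d}$. These dilates have total measure at most $e^{8\eps d}\|f\|_1$.

If $\|f_{k,l}\|_1\ge d^{-2}\|f\|_1$, we normalize $f_{k,l}$ and dilate by $2^{-k}$. Proposition \ref{prop:flat} then applies, since $DV\le d^2e^{13\eps d}\le e^{14\eps d}$. Otherwise we use $\|M^k\|_{L^1\to L^1}\lesssim d$. In both cases
\begin{equation}\label{eq:deep}
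\|M^kf_{k,l}\|_1\lesssim d2^{-l/12}\|f_{k,l}\|_1+d^{-1}\|f\|_1.
\end{equation}

\medskip\noindent\textbf{Step 3: conclusion.}
Apply Proposition \ref{prop:single} to the middle term of \eqref{eq:split}. Apply \eqref{eq:deep} and Chebyshev's inequality to the last term. Summing over $k$, we obtain
\[
|\{M_{[1,d]}f>3\}|\lesssim\big(1+l_0d(\log\log d)^{-1/36}+d2^{-l_0/12}\big)\|f\|_1.
\]
The choice $l_0:=\lceil\log_2\log\log d\rceil$ gives the bound for $C(B^\infty(d),1)$. The discrete constant is the same by \cite[Theorem 1]{KMPW}.
\end{proof}

\section{An energy estimate for approximate random walks: Proof of Theorem \ref{thm:q}}\label{sec:q}

We first prove a maximal inequality for positive approximate solutions of a nonlocal heat equation. We test the equation against bounded functions of the solution, as in the theory of parabolic equations with $L^1$ data \cite{BG}. This gives half a derivative in time, and the Rademacher--Menshov argument does the rest. For the exact heat flow, a comparable half-derivative bound was obtained in \cite{SpSt} by partial balayage.

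Let $\chi_0$ be the probability density on $\RR$ proportional to
\[
v\mapsto\int_{-1}^1\Big(\frac{\sin((v+t)/4)}{v+t}\Big)^4\dif t.
\]
It is even, has spectrum in $[-1,1]$, and satisfies $|\chi_0'(v)|\lesssim\chi_0(v)\simeq(1+|v|)^{-4}$. For $\eps\in(0,1]$ put $\chi(v):=\eps\chi_0(\eps v)$ and $\omega(v):=1+\eps|v|$. We consider functions of the form
\begin{equation}\label{eq:u}
u(s,x)=\int_\RR\chi(s-t)g(t,x)\dif t,
\end{equation}
where $g$ is bounded and each $g(t,\cdot)$ is a probability density on $\RR^d$. They satisfy
\begin{equation}\label{eq:harnack}
u(s,x)\lesssim\omega(v)^4u(s-v,x),\qquad s,v\in\RR.
\end{equation}
We write $\nabla_yh(x):=h(x+y)-h(x)$.

\begin{proposition}\label{prop:energy}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $N\in\DD$, $N\ge2$, let $\nu$ be a finite positive symmetric measure on $\RR^d$, and let $u$ be as in \eqref{eq:u}. Suppose that for $|s|\le4N$
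\begin{equation}\label{eq:evol}
\partial_su(s)=\int\nabla_y\big(u(s)+R_y(s)\big)\dif\nu(y)+\mathcal E(s),
\qquad
R_y(s)=\int k_{s,y}(v)u(s-v)\dif v,
\end{equation}
with real kernels $k_{s,y}=k_{s,-y}$ satisfying $|k_{s,y}|\le c_0\eps\omega^{-9}$. Then
\[
\Big\|\sup_{0\le s\le N}u(s)\Big\|_{1,\infty}\lesssim Q(\log N)^2,
\qquad
Q:=1+\frac{\nu(\RR^d)}\eps+\int_{-4N}^{4N}\|\mathcal E(s)\|_1\dif s.
\]
\end{proposition}

\begin{proof}
Multiply $u$ and $\mathcal E$ by an arbitrary $m>0$, so that $\|u(s)\|_1=m$; the value of $Q$ is kept as before. It suffices to show that $\sup_{0\le s\le N}u(s)\lesssim1$ outside a set of measure $O(Qm(\log N)^2)$.

Put $w:=u/(1+u)$ and $\psi:=(1+u)^{-2}$, so that $\partial_sw=\psi\,\partial_su$. For $a=u(s,x)$ and $b=u(s,x+y)$ define
\[
\rho(s,x,y):=\frac1{(1+a)(1+b)^2}+\frac1{(1+a)^2(1+b)}.
\]
A direct calculation shows that
\begin{equation}\label{eq:rho}
\nabla_y\psi=-\rho\nabla_yu,\qquad
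|\nabla_yw|\le\rho^{1/2}|\nabla_yu|,\qquad
\min\{\psi(x),\psi(x+y)\}\le\rho^{1/2}.
\end{equation}
Below, double integrals are taken with respect to $\dif x\dif\nu(y)$. Consider the energy
\[
D(s):=\iint\rho(s)|\nabla_yu(s)|^2.
\]
Since $|\nabla_y\psi|\le1$, we have $D\le2m\nu(\RR^d)$. By \eqref{eq:harnack}, $\rho(s)\lesssim\omega(v)^{12}\rho(s-v)$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:Rsmall}
\iint\rho(s)|\nabla_yR_y(s)|^2
\lesssim c_0^2\int\eps\omega(v)^{-16}\omega(v)^{12}D(s-v)\dif v
\lesssim c_0^2\,\chi*D(s).
\end{equation}
By symmetry in $y$, equation \eqref{eq:evol} implies, for bounded $\varphi$, that
\begin{equation}\label{eq:weak}
\int\varphi\,\partial_su=-\frac12\iint\nabla_y\varphi\,\nabla_y(u+R_y)+\int\varphi\,\mathcal E.
\end{equation}

\medskip\noindent\textbf{Step 1: the total energy.}
Take $\varphi=\psi(s)$ in \eqref{eq:weak}. By \eqref{eq:rho} and \eqref{eq:Rsmall},
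\begin{equation}\label{eq:diss}
\frac{\mathrm d}{\mathrm ds}\int w\ge\frac14D-Cc_0^2\,\chi*D-\|\mathcal E\|_1.
\end{equation}
Let $0\le\eta\le1$ be a Lipschitz function of total variation $2$, equal to $1$ on $[-3N,3N]$ and supported in $[-4N,4N]$. Then $\|\chi*\eta-\eta\|_{L^1(\RR)}\lesssim1/\eps$, so
\[
\int\eta\,(\chi*D)\le\int\eta D+O(m\nu(\RR^d)/\eps).
\]
Integrate \eqref{eq:diss} against $\eta$ and use $0\le\int w\le m$. If $c_0$ is small, the term with $\chi*D$ can be absorbed. We conclude that
\begin{equation}\label{eq:F}
\int_{-3N}^{3N}F(s)\dif s\lesssim Qm,
\qquad\text{where}\quad F:=D+\chi*D+\|\mathcal E\|_1.
\end{equation}

\medskip\noindent\textbf{Step 2: increments.}
Let $-3N\le s<s'\le3N$ and $z:=w(s')-w(s)$. Then $|z|\le1$ and
\[
\|z\|_2^2=\int_s^{s'}\int z\,\psi(t)\,\partial_tu(t)\dif x\dif t.
\]
By \eqref{eq:rho}, at time $t$ we have $|\nabla_y(z\psi)|\le\rho|\nabla_yu|+\rho^{1/2}|\nabla_yz|$. We also have $\iint|\nabla_yz|^2\le2D(s)+2D(s')$. Hence \eqref{eq:weak} with $\varphi=z\psi(t)$, together with \eqref{eq:Rsmall}, gives
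\begin{equation}\label{eq:half}
\|w(s')-w(s)\|_2^2\lesssim\int_s^{s'}F(t)\dif t+(s'-s)\big(F(s)+F(s')\big).
\end{equation}

\medskip\noindent\textbf{Step 3: the maximum.}
For $t\in[-N,0]$ and $h\in\DD\cap[1,2N]$ put
\[
S_h(t):=\sum_{0\le n<2N/h}\|w(t+(n+1)h)-w(t+nh)\|_2^2.
\]
By \eqref{eq:F} and \eqref{eq:half}, the average of $S_h$ over $[-N,0]$ is $O(Qm)$. Choose $t$ with $\sum_hS_h(t)\lesssim Qm\log N$. Splitting $[0,n]$ into dyadic intervals of distinct lengths, we get
\[
\Big\|\max_{0\le n\le2N}w(t+n)\Big\|_2^2
\lesssim\|w(t)\|_2^2+\log N\sum_hS_h(t)\lesssim Qm(\log N)^2.
\]
Since $w>1/2$ where $u>1$, we have $\max_nu(t+n)\le1$ outside a set of measure $O(Qm(\log N)^2)$. Finally, $\sup_{0\le s\le N}u(s)\lesssim\max_nu(t+n)$ by \eqref{eq:harnack}.
\end{proof}

The kernels $k_{s,y}$ will come from Fourier multipliers in $s$.

\begin{lemma}\label{lem:mult}
Let $b$ be smooth on $[-2\eps,2\eps]$, with $b(-\theta)=\overline{b(\theta)}$ and $|(\eps\partial_\theta)^n(b-1)|\le c$ for $0\le n\le9$. Then the multiplier $b$ acts on bounded functions with spectrum in $[-\eps,\eps]$ as $h\mapsto h+k*h$, where $k$ is real and $|k|\lesssim c\eps\omega^{-9}$.
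\end{lemma}

\begin{proof}
Take $\hat k(\theta):=(b(\theta)-1)\phi(\theta/\eps)$, where $\phi\in C_c^\infty(-2,2)$ is real, even and equal to $1$ near $[-1,1]$. Then integrate by parts.
\end{proof}

Fix $q\in[1,\infty)$. In the rest of this section constants may depend on $q$. Let $r_0:=(d/q)^{1/q}$. Let $\mu_s$ be the uniform probability measure on the $q$-ball of radius $r_0e^{s/d}$. Let $\sigma_s$ be the cone measure on its boundary, that is, the radial projection of $\mu_s$. Then
\begin{equation}\label{eq:polar}
\mu_s=\int_0^\infty e^{-a}\sigma_{s-a}\dif a,
\qquad
\partial_s\mu_s=\sigma_s-\mu_s.
\end{equation}
The measure $K_s:=\int\chi(s-t)\sigma_t\dif t$ satisfies $\mu_s\lesssim\eps^{-1}K_s$. Its density is
\[
K_s(y)=|B^q_{r_0}|^{-1}\chi(\ell(y)-s)e^{-\ell(y)},
\qquad
\ell(y):=d\log(|y|_q/r_0).
\]

Let $\xi_1,\dots,\xi_d$ be independent with density proportional to $e^{-|t|^q}$, and let $T$ be an independent uniform point of $[-1,1]$. Put
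\[
\Delta(z,t):=|z+t|^q-|z|^q,\qquad\Delta:=\Delta(\xi_1,T).
\]
Let $P$ be the law of $Te_i$, where $e_i$ is a uniformly chosen coordinate vector. One step of the walk $P$ acts on $K_s$ almost like a random shift of $s$.

\begin{lemma}\label{lem:step}
For all $s\in\RR$ we have
\[
\|P*K_s-\EE K_{s+\Delta}\|_1\lesssim_{q,\eps}d^{-1/2}+|s|/d.
\]
\end{lemma}

\begin{proof}
Dilation by $e^{-s/d}$ changes $P$ by $O(|s|/d)$ in total variation, so we may assume that $s=0$. We use the representation of the cone measure from \cite{SZ}. If $\ell$ is an independent variable with density $\chi$, then
\[
Y:=\gamma\xi,\qquad\gamma:=r_0e^{\ell/d}/|\xi|_q,
\]
has density $K_0$, and $\ell(Y)=\ell$. The variable $|\xi|_q^q$ has mean and variance equal to $d/q$. Hence the event
\[
\Omega:=\big\{|\ell|\le\sqrt d,\ \big||\xi|_q^q-d/q\big|\le d/(2q)\big\}
\]
satisfies $\PP[\Omega^c]\lesssim1/d$ and $\EE[\ind\Omega(\gamma-1)^2]\lesssim1/d$. Also, $\gamma\simeq1$ on $\Omega$.

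Let $h(v):=e^{-v}\chi(\ell+v)/\chi(\ell)$. Then $|h(v)|+|h'(v)|\lesssim e^{2|v|}$ uniformly in $\ell$, and
\[
\frac{P*K_0(Y)}{K_0(Y)}=\frac1d\sum_{j=1}^d\EE_Th(\Delta_j),
\qquad
\Delta_j:=\frac dq\log\Big(1+\frac qde^{-q\ell/d}\Delta(\gamma\xi_j,T)\Big).
\]
On $\Omega$ we have $|\Delta(\gamma\xi_j,T)|\lesssim(1+|\xi_j|)^{q-1}\lesssim d^{1-1/q}$. Expanding the logarithm gives
\[
|\Delta_j|\lesssim(1+|\xi_j|)^{q-1},
\qquad
|\Delta_j-\Delta(\xi_j,T)|\lesssim(d^{-1/2}+|\gamma-1|)(1+|\xi_j|)^{2q}.
\]
The variable $\exp((1+|\xi_j|)^{q-1})$ has moments of all orders. So replacing each $\Delta_j$ by $\Delta(\xi_j,T)$ changes the average by $O(d^{-1/2})$ in $L^1(\Omega)$.

Given $\ell$, the variables $\EE_Th(\Delta(\xi_j,T))$ are independent and identically distributed, with bounded variance. Their average is therefore within $O(d^{-1/2})$ of their mean in $L^1$. The substitution $(z,t)\mapsto(z+t,-t)$ shows that this mean equals
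\[
\EE\Big[e^{-\Delta}\frac{\chi(\ell+\Delta)}{\chi(\ell)}\,\Big|\,\ell\Big]
=\EE\Big[\frac{\chi(\ell-\Delta)}{\chi(\ell)}\,\Big|\,\ell\Big]
=\frac{\tilde K(Y)}{K_0(Y)},
\qquad\tilde K:=\EE K_\Delta.
\]
Both $\tilde K$ and $P*K_0$ are probability densities, and $\tilde K\lesssim K_0$. Thus
\[
\|P*K_0-\tilde K\|_1=2\,\EE\,\frac{(\tilde K-P*K_0)_+(Y)}{K_0(Y)}\lesssim d^{-1/2}+\PP[\Omega^c].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:q}]
Since $\EE e^{-\Delta}=1$ and $\Delta$ is not constant, we have $a_q:=\EE\Delta>0$. The function
\[
b(\theta):=\frac{ia_q\theta}{\EE e^{i\theta\Delta}-1}
\]
is smooth near the origin, with $b(0)=1$. Fix $\eps=\eps(q)$ so small that the kernel from Lemma \ref{lem:mult} satisfies $|k|\le c_0\eps\omega^{-9}$.

Let $f$ be a bounded probability density. Put $u(s):=K_s*f$ and $\mathcal E_0(s):=\EE u(s+\Delta)-P*u(s)$. Then
\[
\EE u(s+\Delta)-u(s)=\int\nabla_yu(s)\dif P(y)+\mathcal E_0(s).
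\]
Apply $h\mapsto h+k*h$ in the variable $s$. As $u(\cdot,x)$ has spectrum in $[-\eps,\eps]$, the left-hand side becomes $a_q\partial_su$. This is \eqref{eq:evol} with
\[
\nu=P/a_q,\qquad k_{s,y}=k,\qquad\mathcal E=(\mathcal E_0+k*\mathcal E_0)/a_q.
\]
Lemma \ref{lem:step} gives $\|\mathcal E(s)\|_1\lesssim d^{-1/2}+|s|/d$. For $N\simeq\sqrt d$ we thus have $Q\lesssim1$, and Proposition \ref{prop:energy} yields
\[
\Big\|\sup_{0\le s\le N}\mu_s*f\Big\|_{1,\infty}\lesssim(\log d)^2.
\]
By dilation, the same bound holds on every interval of length $N$. The radii in $[1,d]$ correspond to an interval of $s$ of length $d\log d$, which is covered by $O(\sqrt d\log d)$ such intervals. Summing the measures of the level sets and using \eqref{eq:NT} completes the proof.
\end{proof}

\section{An exact identity for the cross-polytope: Proof of Theorem \ref{thm:1}}\label{sec:1}

We keep the notation of Section \ref{sec:q}, with $q=1$ and $r_0=d$. Let $P_v$ be the uniform probability measure on $\{\pm ve_1,\dots,\pm ve_d\}$, and let $L_v:=P_v-\delta_0$, where $\delta_0$ is the Dirac mass at the origin. The following identity will let us apply Proposition \ref{prop:energy} with $N\simeq d/\log d$ in place of $\sqrt d$.

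\begin{lemma}\label{lem:exact}
For every $s\in\RR$ we have
\[
\partial_s\mu_s=2\int_0^\infty e^{-a}L_{v(s,a)}*\sigma_{s-a}\dif a,
\qquad
v(s,a):=de^{s/d}(1-e^{-a/d}).
\]
\end{lemma}

\begin{proof}
Let $\Sigma_t:=\partial_t\ind{B^1_t}$. This is the multiple of the cone measure on $\partial B_t^1$ with mass $d|B_t^1|/t$. Take the Fourier transform in space and the Laplace transform in $t$. The transform of $\Sigma_t$ is
\[
H(z)=\int_{\RR^d}e^{-z|y|_1-iy\cdot\theta}\dif y=\prod_{j=1}^d\frac{2z}{z^2+\theta_j^2},\qquad z>0.
\]
Therefore the transform of $t\Sigma_t-d\ind{B^1_t}$ is
\[
-H'(z)-\frac{d\,H(z)}z
=2H(z)\sum_{j=1}^d\Big(\frac z{z^2+\theta_j^2}-\frac1z\Big)
=2H(z)\int_0^\infty e^{-zv}\sum_{j=1}^d(\cos(v\theta_j)-1)\dif v.
\]
It follows that
\[
t\Sigma_t-d\ind{B^1_t}=2d\int_0^tL_v*\Sigma_{t-v}\dif v.
\]
Put $t=de^{s/d}$, divide by $d|B^1_t|$, and substitute $(1-v/t)^d=e^{-a}$. By \eqref{eq:polar}, this is the claim.
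\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $\eps:=c/\log d$, where $c>0$ is a small absolute constant, and take $N\in\DD$ with $\eps d/2<N\le\eps d$. For a bounded probability density $f$ put
\[
u(s):=\int\chi(s-t)\,\mu_t*f\dif t,
\qquad
\tilde u(s):=\int\chi(s-t)\,\sigma_t*f\dif t.
\]
Then $\tilde u=u+\partial_su$ by \eqref{eq:polar}, and $\mu_s*f\lesssim\eps^{-1}u(s)$ by \eqref{eq:mono}.

Apply Lemma \ref{lem:exact} at time $t$ and put $z:=s-t+a$. The length of the jump is then
\[
v(t,a)=e^{s/d}\alpha,\qquad\alpha:=de^{-z/d}(e^{a/d}-1).
\]
In the variables $(z,\alpha)$ we obtain
\begin{equation}\label{eq:zalpha}
\partial_su(s)=2\int_\RR\int_0^\infty\chi(z-a)e^{-a}\frac{\partial a}{\partial\alpha}\,L_{e^{s/d}\alpha}*\sigma_{s-z}*f\dif\alpha\dif z,
\end{equation}
where $a=d\log(1+\alpha e^{z/d}/d)$.

The weight $\chi(z-a)e^{-a}\partial_\alpha a$ is a probability density in $(z,\alpha)$, and so is $\chi(z-\alpha)e^{-\alpha}$. For $|z|,\alpha\le\sqrt d$ we have
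\[
|a-\alpha|+|\partial_\alpha a-1|\lesssim(1+\alpha)(|z|+\alpha)/d\lesssim1.
\]
In this region the ratio of the two densities is therefore $1+O((1+\alpha)(|z|+\alpha)/d)$. The second density gives mass $O((\eps\sqrt d)^{-3})$ to the complement. Hence their distance in $L^1$ is $O(1/(\eps d))$.

Let $|s|\le4N$ and $\beta:=e^{-s/d}$, so that $|\beta-1|\lesssim\eps$. In \eqref{eq:zalpha} we replace the first density by the second, substitute $\alpha=\beta v$, and discard the range $v>2\log d$. This gives
\[
\partial_su(s)=2\int_0^{2\log d}\beta e^{-\beta v}L_v*\tilde u(s-\beta v)\dif v+\mathcal E(s),
\qquad
\|\mathcal E(s)\|_1\lesssim\frac1{\eps d}.
\]
This has the form \eqref{eq:evol} with $\nu:=2\int_0^{2\log d}e^{-v}P_v\dif v$. Indeed, for $y=\pm ve_j$ we define $u(s)+R_y(s)$ by applying to $u$ the multiplier
\[
b(\theta):=\beta e^{(1-\beta)v}(1+i\theta)e^{-i\beta v\theta}
\]
and evaluating at $s$. Since $\eps(1+v)\lesssim c$, we have $|(\eps\partial_\theta)^n(b-1)|\lesssim c$ on $[-2\eps,2\eps]$ for $0\le n\le9$. If $c$ is small, Lemma \ref{lem:mult} provides admissible kernels $k_{s,y}$.

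Proposition \ref{prop:energy} now applies with $Q\lesssim\log d$, and we get
\[
\Big\|\sup_{0\le s\le N}\mu_s*f\Big\|_{1,\infty}\lesssim\eps^{-1}Q(\log N)^2\lesssim(\log d)^4.
\]
An interval of length $d\log d$ is covered by $O((\log d)^2)$ intervals of length $N$. The theorem follows from \eqref{eq:NT} and dilation invariance.
\end{proof}

\end{document}
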